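\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1} }
\newcommand{\done}{\hfill$\bullet$\par\medskip}
\newcommand{\T}{{\cal T}}

\begin{document}

\begin{center}
{\Large\bf On Chain Models of Birman--Murakami--Wenzl Type and Critical Exponents of the Honeycomb $O(n)$ Model}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1cm}
\noindent
{\bf Abstract.} The largest eigenvalues of the open and periodic loop transfer matrices associated with the Izergin--Korepin baxterization of the Birman--Murakami--Wenzl algebra are identified, and their finite-size corrections are computed rigorously. This proves, in finite-size form, the predicted central charge and all bulk and surface $k$-leg exponents of the critical honeycomb $O(n)$ model for $0\le n\le2$. Consequences for self-avoiding walks are given.

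\section*{Introduction}

Isaev and Ogievetsky \cite{IO} constructed solutions of the reflection equation, and commuting transfer matrices of open chains, for the Hecke and Birman--Murakami--Wenzl (BMW) algebras. Since \cite{Skl}, a main purpose of such constructions has been to determine the critical behaviour of a long chain with boundaries. The BMW algebra has two baxterizations. In the representation of type $SO_q(3)$ one of them is the Izergin--Korepin $R$-matrix \cite{IK}. Written in terms of loops \cite{N90}, it contains the honeycomb $O(n)$ model at Nienhuis's critical point \cite{N82} and, for $n=0$, the self-avoiding walk.

The exponents of this model were predicted in \cite{N82}, \cite{Car}, \cite{DS}. They should govern the $1/L$ corrections to the leading eigenvalues on a cylinder or strip of width $L$ (see \cite{Car}, \cite{BCN}). The Bethe Ansatz calculations of \cite{Bax}, \cite{BB}, \cite{WBN}, \cite{BS} agree with the predictions. They assume, however, that the largest eigenvalue comes from a particular pattern of Bethe roots and that these roots have the expected behaviour for large $L$.

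Rigorous results include conformal invariance for $n=1$ (see \cite{SW}, \cite{CS}), the critical fugacity for $n=0$ \cite{DCS} and the existence of macroscopic loops for $1\le n\le2$ \cite{DGPS}. For the six-vertex model, which is of Hecke type, the Bethe Ansatz analysis was justified in \cite{YY}, \cite{Koz}, \cite{DKKMT}, and convergence to the free field is now known \cite{DKLM}, \cite{OAI}. There the leading eigenvalue can be identified at a free fermion point or in a limit of large anisotropy. For the $O(n)$ model no such starting point is available in all sectors, and we know of no earlier proof of the formulas for general $n$.

In this paper the formulas are proved. The main new step is an induction on the length of the chain: one site is removed by a continuous deformation which keeps both integrability and positivity. On the strip the site is absorbed in the solution of the reflection equation and then decoupled. On the cylinder two sites are fused into one.

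The last Section treats self-avoiding walks and states what remains open.

\section{Transfer matrices of the loop model}

Let $\pi/8\le\lambda\le3\pi/8$ and
\begin{equation}
g=2-\frac{4\lambda}{\pi},\qquad n=-2\cos\pi g,\qquad
x=\frac1{2\cos\lambda}=\frac1{\sqrt{2\pm\sqrt{2-n}}}.
\end{equation}
The range $1\le g\le3/2$ (upper sign) is the critical line, and $1/2\le g<1$ is the dense branch.

A {\it face} is a square with sides S, E, N, W, some of which are joined in pairs by disjoint strands. For a spectral parameter $u$ its weights are
\begin{equation}\label{wts}
\begin{array}{ll}
\rho_1=\sin2\lambda\sin3\lambda+\sin u\sin(3\lambda-u)&\mbox{(empty)},\\
\rho_2=\sin u\sin(3\lambda-u)&\mbox{(SN or WE)},\\
\rho_3=\sin2\lambda\sin(3\lambda-u)&\mbox{(SW or NE)},\\
\rho_4=\sin2\lambda\sin u&\mbox{(SE or NW)},\\
\rho_5=\sin(2\lambda-u)\sin(3\lambda-u)&\mbox{(SW and NE)},\\
\rho_6=\sin u\sin(u-\lambda)&\mbox{(SE and NW)}.
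\end{array}
\end{equation}
They are non-negative for $\lambda\le u\le2\lambda$. We picture the face as a unit rhombus with SW angle $\pi u/3\lambda$, as in \cite{GM}. For $u=\lambda$ or $2\lambda$ it is, up to the factor $\rho_1$, a pair of equilateral triangles. Each triangle has weight $1$ if it is empty and $x$ if it carries a strand. This is the honeycomb $O(n)$ model.

A {\it link state} on $L$ sites is a planar diagram in a half-strip or half-cylinder, up to isotopy. Each site is vacant, or is joined to another site by an arc, or carries a {\it leg} going to infinity. The states with $k$ legs span a space $W_{L,k}$. Diagrams act on it by concatenation. A contractible loop gives the factor $n$, and joining two legs gives zero. On the cylinder there is also a twist $\omega=e^{i\pi\varphi}$. The winding of the legs is removed at the cost of $\omega^{\pm1}$ for each leftward or rightward passage through a seam, and a non-contractible loop gives $\tilde n=2\cos\pi\varphi$.

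Fix inhomogeneities $\zeta_1,\dots,\zeta_L$. We use three transfer matrices.
\begin{itemize}
\item On the cylinder, $T$ is the periodic row of faces with parameters $u-\zeta_j$.
\item On the strip, $S$ is the row with parameters $3\lambda/2-\zeta_j$ whose two end sides are vacant.
\item On the strip, $D$ is Sklyanin's double row. The lower faces have parameters $u-\zeta_j$ and the upper ones $3\lambda-u-\zeta_j$. The two left end sides are both vacant, with weight $\sin(3\lambda/2+u)$, or joined to each other, with weight $\sin(3\lambda/2-u)$. These weights solve the reflection equation \cite{YB}. At the right end $u$ is replaced by $3\lambda-u$.
\end{itemize}
At $u=3\lambda/2$ we have $D=\sin^2(3\lambda)\,S^2$.

The honeycomb transfer matrix $H_L$ is $T/\rho_1^L$ at $u=\lambda$, $\zeta_j=0$ on the cylinder. On the strip it is $S/\rho_1^L$ at $\zeta_j=\lambda/2$. Let $\Lambda_{L,k}$ be its spectral radius on $W_{L,k}$.

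\head{Theorem.} {\it Fix $g\in[1/2,3/2]$ and $k\ge0$. For $k\ge1$ let $\varphi=0$. For $k=0$ assume $0\le\varphi\le1/2$ and $2\varphi<g$ on the cylinder, and $g>2/3$ on the strip. There is $\delta>0$ such that, as $L\to\infty$,
\begin{equation}\label{cyl}
\log\Lambda_{L,k}=Lf-\frac{\sqrt3\,\pi}{L}\left(\frac{gk^2}8+\frac{\varphi^2}{2g}-\frac1{12}\right)+O(L^{-1-\delta})
\end{equation}
on the cylinder, and
\begin{equation}\label{str}
\log\Lambda_{L,k}=Lf+f_s-\frac{2\pi}{\sqrt3\,L}\left(\frac{(gk+g-1)^2}{4g}-\frac1{24}\right)+O(L^{-1-\delta})
\end{equation}
on the strip. Here
\begin{equation}\label{free}
f=2\log x+\int_{-\infty}^{\infty}
\frac{\sinh((\frac\pi2-\lambda)p)\,\sinh\lambda p}{p\,\sinh\frac{\pi p}2\,(2\cosh\lambda p-1)}\,dp,
\end{equation}
and $f_s$, given in (\ref{fs}), does not depend on $k$.}

\medskip
The bracket in (\ref{str}) is $h_k-c/24$. The bracket in (\ref{cyl}) is $x_k-c/12$ for $k\ge1$, and $-c/12$ for $k=0$, $\tilde n=n$. Here
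\[
c=1-\frac{6(g-1)^2}g,\qquad x_k=\frac{gk^2}8-\frac{(g-1)^2}{2g},\qquad h_k=\frac{gk^2}4+\frac{(g-1)k}2
\]
are the predicted central charge and the bulk and surface exponents.

\medskip
We recall the algebraic identities which enter the proof. Put
\[
u=\tfrac32\lambda-iw,\qquad z_j=i\zeta_j,\qquad F^{[a]}(w)=F(w+ia\lambda/2),
\]
and let $\T(w)$ stand for $T$ on the cylinder and $D$ on the strip. Define
\[
A=\alpha\,\phi^{[-3]}\phi^{[-1]},\qquad B=\beta\,\phi^{[-3]}\phi^{[3]},\qquad C=\gamma\,\phi^{[1]}\phi^{[3]}.
\]
On the cylinder $\phi=\prod_j\sinh(w-z_j)$, $\alpha=1/\gamma=(-1)^k\omega$ and $\beta=1$. On the strip $\phi=\prod_j\sinh(w-z_j)\sinh(w+z_j)$ and
\begin{align*}
\alpha(w)=\gamma(-w)&=-\frac{\sinh(2w-3i\lambda)}{\sinh(2w+i\lambda)}\tanh w\,\sinh(w-i\lambda)\cosh(w+i\lambda),\\
\beta(w)&=\frac{\sinh(2w-3i\lambda)\sinh(2w+3i\lambda)}{\sinh(2w-i\lambda)\sinh(2w+i\lambda)}\sinh(w-i\lambda)\sinh(w+i\lambda).
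\end{align*}
In both cases $A^{[-1]}C^{[1]}=B^{[-1]}B^{[1]}$. The facts (a)--(c) below are known consequences of the Yang--Baxter, reflection and fusion equations. See \cite{N90}, \cite{YB}, \cite{Hao} and, in terms of loops, \cite{MP}, \cite{BMS}.

\head{(a)} The matrices $\T(w)$ commute. The matrix $T$ is a Laurent polynomial in $e^{2w}$ with exponents between $-L$ and $L$. The matrix $D$ is a polynomial in $\sinh^2w$ of degree at most $2L+1$. As $w\to\pm\infty$,
\begin{equation}\label{asym}
\frac{\T}{B}\to1+\Omega_\pm+\Omega_\pm^{-1},\qquad
\Omega_\pm=\begin{cases}\omega\,(-e^{\mp2i\lambda})^k&\mbox{(cylinder)},\\ -e^{\mp4i\lambda(k+1)}&\mbox{(strip)}.\end{cases}
\end{equation}

\head{(b)} For generic inhomogeneities, at each point $w=z_j$,
\begin{equation}\label{fus}
\begin{gathered}
\T^{[3]}\T^{[-3]}=C^{[3]}A^{[-3]},\\
\T^{[3]}\T^{[-1]}=\frac{C^{[3]}A^{[-1]}}{B^{[1]}}\,\T^{[1]},\qquad
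\T^{[-3]}\T^{[1]}=\frac{A^{[-3]}C^{[1]}}{B^{[-1]}}\,\T^{[-1]}.
\end{gathered}
\end{equation}
On the strip, in addition,
\begin{equation}\label{spec}
\T(-3i\lambda/2)=A(-3i\lambda/2).
\end{equation}
The scalar coefficients in these identities do not depend on $k$ or $\omega$. In our normalization they are read off from the eigenvalue $A+B+C$ on the line $W_{L,L}$.

\head{(c)} Let $\check R(u)$ be the face acting on two adjacent sites, turned so that $\check R(0)$ is scalar. Then $\check R(\zeta_{j+1}-\zeta_j)\,T=T'\,\check R(\zeta_{j+1}-\zeta_j)$, where $T'$ has $\zeta_j$ and $\zeta_{j+1}$ exchanged. We have $\check R(2\lambda)=\rho_1Y^*Y$, where the triangle $Y$ merges two sites and the triangle $Y^*$ splits one. The operator $YY^*$ is diagonal and invertible. Displaying only the affected inhomogeneities,
\begin{equation}\label{tri}
Y\,T_{(-\lambda,\lambda)}=\eta\,T_{(0)}\,Y,\qquad T_{(\lambda,-\lambda)}\,Y^*=\eta\,Y^*\,T_{(0)},
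\end{equation}
where $\eta(w)=\sinh(w+5i\lambda/2)\sinh(w-5i\lambda/2)$.

\head{(d)} Summing over the orientations of the strands turns $T$ into the twisted Izergin--Korepin transfer matrix on $({\bf C}^3)^{\otimes L}$ \cite{N90}. For generic $\omega$ it identifies $W_{L,k}$ with the subspace of weight $k$ (apply \cite{MS} to each set of occupied sites). Facts (a) and (b) hold in all weights $-L\le k\le L$. In this representation $T=\omega T_++T_0+\omega^{-1}T_-$. The matrix $T_+$ is triangular. Its $3^L$ diagonal entries are the products over the sites of $\rho_5$, $\rho_2$ or $\rho_6$, for site weight $1$, $0$ or $-1$.

\medskip
A non-negative matrix is {\it primitive} if one of its powers has positive entries.

\head{Proposition 1.} {\it Assume that $k\ge1$ and $\omega=1$, or that $k=0$, $n>0$ and $\tilde n\ge0$. A row of faces with $\rho_1,\dots,\rho_4>0$ and $\rho_5,\rho_6\ge0$, periodic or with vacant ends, is primitive on $W_{L,k}$.}

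\head{Proof.} The row can leave any state unchanged. It can also move one strand to an adjacent vacancy, create an arc on two adjacent vacancies, or join two adjacent strands, leaving the other sites unchanged. These moves remove all arcs: close an innermost arc if $k=0$, and join an end of an arc to a neighbouring leg if $k\ge1$. They connect all states without arcs. Finally, they build any state from a state without arcs, outer arcs first. \done

Thus $\Lambda_{L,k}$ is the growth rate per row of the partition function with $k$ strands running along the cylinder or strip.

\section{Real solutions of the Bethe equations}

Let $M=L-k$. For real numbers $v_1,\dots,v_M$ put $Q=\prod_j\sinh(w-v_j)$ on the cylinder and $Q=\prod_j\sinh(w-v_j)\sinh(w+v_j)$ on the strip. The usual Ansatz for an eigenvalue is
\begin{equation}\label{tau}
\tau=A\,\frac{Q^{[5]}}{Q^{[1]}}+B\,\frac{Q^{[3]}Q^{[-3]}}{Q^{[1]}Q^{[-1]}}+C\,\frac{Q^{[-5]}}{Q^{[-1]}}.
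\end{equation}

For $0<a<\pi$ let $\theta_a(v)=\frac1\pi\arctan(\tanh v\cot a)$, so that $\theta_a(\infty)=\frac12-\frac a\pi$. Put $\vartheta=\theta_\lambda-\theta_{2\lambda}$ and
\begin{equation}\label{J}
J(v)=\vartheta'(v)=\theta_\lambda'(v)\,\frac{1+(1-2\cos2\lambda)\cosh2v}{\cosh2v-\cos4\lambda}.
\end{equation}
On the cylinder let $I_j=j-(M+1)/2$ and
\[
Z(v)=\frac\varphi2+\sum_{l}\theta_\lambda(v-z_l)+\sum_l\vartheta(v-v_l).
\]
On the strip let $I_j=j$ and
\[
Z(v)=2\theta_{\lambda/2}(v)-\vartheta(2v)+\sum_{l,\pm}\theta_\lambda(v\pm z_l)+\sum_{l,\pm}\vartheta(v\pm v_l).
\]
We allow real $z_l$. We also allow $z_l=i\zeta$ with $|\zeta|<\lambda$, occurring in opposite pairs on the cylinder. The function $Z$ is then real, because $\theta_\lambda(v+i\zeta)+\theta_\lambda(v-i\zeta)=\theta_{\lambda+\zeta}(v)+\theta_{\lambda-\zeta}(v)$.

An {\it ordered solution} is a solution of
\begin{equation}\label{BE}
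F_j(v_1,\dots,v_M):=Z(v_j)-I_j=0\qquad(j=1,\dots,M)
\end{equation}
with $v_1<\dots<v_M$, and with $v_1>0$ on the strip.

For real $w$ the definitions give
\[
{\sf a}:=\frac{A^{[-1]}Q^{[4]}Q^{[-2]}}{B^{[-1]}Q^{[-4]}Q^{[2]}}=-e^{2\pi i(Z(w)-I_1)},
\]
and we have
\begin{equation}\label{half}
\begin{split}
\tau^{[-1]}Q^{[-2]}-C^{[-1]}Q^{[-6]}&=B^{[-1]}Q^{[2]}Q^{[-4]}\,\frac{1+{\sf a}}Q\\
&=\frac{A^{[-1]}}{B^{[1]}}\left(\tau^{[1]}Q^{[2]}-A^{[1]}Q^{[6]}\right).
\end{split}
\end{equation}
Hence, for an ordered solution, the zeros of $Q$ produce no poles of $\tau$. On the strip the poles of $\alpha,\beta,\gamma$ cancel as well, since $\tau$ is even and $i\pi$-periodic and ${\sf a}(0)={\sf a}(i\pi/2)=-1$. Thus $\tau$ has the polynomial form described in (a). It satisfies (\ref{asym}) and (\ref{spec}) by inspection. It also satisfies (\ref{fus}). This follows from (\ref{half}), because at $w=z_j$
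\[
\tau^{[3]}=C^{[3]}\frac{Q^{[-2]}}{Q^{[2]}},\qquad \tau^{[-3]}=A^{[-3]}\frac{Q^{[2]}}{Q^{[-2]}},\qquad A^{[1]}=C^{[-1]}=0.
\]

We shall need a bound on the roots. Since $v\theta_a(v)=\theta_a(\infty)|v|+O(1)$, the sum $\sum_jv_jF_j$ is, up to a bounded term, at least
\[
\Big(\frac{gL}4-\frac{|\varphi|}2\Big)\sum_j|v_j|-\frac g4\sum_{j<l}|v_j-v_l|
\]
on the cylinder, and at least
\[
\Big(\frac{gL}2-\frac\lambda\pi\Big)\sum_j|v_j|-\frac g2\sum_{j<l}\max(|v_j|,|v_l|)
\]
on the strip. Each sum over pairs is at most $(M-1)\sum_j|v_j|$. Therefore
\begin{equation}\label{coer}
\sum_jv_jF_j\ge\frac{c_0}4\sum_j|v_j|-O(1),\qquad
c_0=\begin{cases}g(k+1)-2|\varphi|&\mbox{(cylinder)},\\ g(2k+3)-2&\mbox{(strip)}.\end{cases}
\end{equation}
Under the assumptions of the Theorem $c_0>0$. For fixed $L$, the real solutions are then bounded locally uniformly in the parameters.

Until Proposition 6 we assume
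\begin{equation}\label{base}
\pi/6<\lambda<\pi/4,\qquad|\varphi|\le1/2.
\end{equation}
Then $g>1$, and by (\ref{J}) the function $J$ is positive and decreases with $|v|$.

\head{Proposition 2.} {\it The system (\ref{BE}) has a unique real solution. It is ordered and depends analytically on the parameters. Denote the corresponding function (\ref{tau}) by $\tau_{L,k}$. On the strip, as $z_L\to+\infty$,
\begin{equation}\label{lim}
\frac{\tau_{L,k}}{\sinh^4z_L}\longrightarrow\tau_{L-1,k'},\qquad k'=\max(k-1,0).
\end{equation}}

\head{Proof.} As in \cite{YY}, $(F_j)$ is the gradient of a function $\Phi$. Its Hessian is positive definite since $J>0$, and $\Phi$ tends to infinity by (\ref{coer}). This gives existence, uniqueness and analyticity. The solution is ordered because $Z$ is increasing, and odd on the strip. Here we use
\[
2\theta_{\lambda/2}(v)-\vartheta(2v)=\theta_{2\lambda}(2v)+\theta_{\lambda/2}(v)+\theta_{(\pi-\lambda)/2}(v).
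\]

Let $z_L\to\infty$ along a sequence on which exactly $m$ roots tend to infinity and the others converge. The finite limits solve the equations of length $L-1$. Suppose $m\ge1$. Average $F_j$ over the escaping roots and omit the contribution of $z_L$, which is non-negative. The terms $\vartheta(v_j-v_l)$ between escaping roots cancel, and the limit gives $g(2k+m)-2\le0$. Hence $k=0$ and $m=1$.

Conversely, $k=m=0$ is impossible: with $L-1$ sites and $L$ roots, bounding each term by its value at infinity gives $F_L\le-\lambda/\pi$. So $L-1-k'$ roots remain. An escaping root contributes factors tending to $1$ in (\ref{tau}), and (\ref{lim}) follows. \done

We call a function $\tau(w)$ an {\it eigenvalue} if $\T(w)\psi=\tau(w)\psi$ for some $\psi\ne0$ and all $w$. Since the matrices commute, this is equivalent to $\det(\ell(\T)-\ell(\tau))=0$ for every linear form $\ell$ in the coefficients. The property therefore persists under limits and analytic continuation.

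A solution of a polynomial system is called {\it simple} if the Jacobian matrix is injective there. A nearby system then has at most one nearby solution, and that solution is simple.

\head{Proposition 3.} {\it The function $\tau_{L,k}$ is an eigenvalue of $\T$ on $W_{L,k}$.}

\head{Proof.} By analyticity we may assume that $\lambda/\pi$ is irrational and that $\varphi$ and the $z_j$ are real and generic.

\smallskip\noindent
\underline{Cylinder.} We count solutions at infinite twist (cf.\ \cite{TV}). Fix $\Omega_+=\Omega$ in (\ref{asym}), and divide the unknown Laurent polynomial in (\ref{fus}) by $1+\Omega+\Omega^{-1}$. Its leading coefficient is now fixed, and the right-hand sides of (\ref{fus}) tend to zero as $\Omega\to\infty$.

The limiting equations say that, for each $j$, the polynomial vanishes at the points $z_j+ia\lambda/2$ with $a$ in one of the pairs $\{3,1\}$, $\{3,-3\}$, $\{-1,-3\}$. These are $2L$ distinct zeros. A polynomial with zero leading coefficient and so many zeros vanishes. It follows that no solution escapes to infinity and that the limiting system has exactly $3^L$ solutions. They are simple, because the linearized equations prescribe the same $2L$ zeros. Hence for large $|\Omega|$ there are at most $3^L$ solutions.

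Now choose in each weight $k$ the twist which gives $\Omega_+=\Omega$. By (d), for large $|\Omega|$ this provides $3^L$ distinct eigenvalues in all, and each of them is a solution. So every solution is an eigenvalue. The set of $\Omega$ for which this fails is constructible and bounded, hence finite. Thus $\tau_{L,k}$ is an eigenvalue in some weight. Its limit (\ref{asym}) at $w=-\infty$ shows that the weight is $k$.

\smallskip\noindent
\underline{Strip.} Put $X=\sinh^2w$ and $t_k=1-2\cos4\lambda(k+1)$. Consider (\ref{fus}) and (\ref{spec}) as a system for a polynomial $\tau=t_kX^{2L+1}+\dots$. We prove by induction on $L$ that $\tau_{L,k}$ is both an eigenvalue and a simple solution. For $L=0$ the only unknown is fixed by (\ref{spec}).

Put $\epsilon=\sinh^{-2}z_L$ and write
\[
\epsilon^2\tau=\tilde\tau(X)+\epsilon\,d\,X^{2L}+\epsilon^2t_kX^{2L+1},\qquad\tilde\tau=tX^{2L-1}+\dots.
\]
In the unknowns $\tilde\tau,d$ the system has a limit as $z_L\to\infty$. Equation (\ref{spec}) and the equations with $j<L$ become those of length $L-1$ for $\tilde\tau$. To find the other three, put $w=z_L+w'$ and note that (\ref{fus}) is unchanged when $\T,A,B,C$ are multiplied by a common function. They become the equations of the one-site cylinder for
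\[
\tfrac14\big(t\,e^{-2w'}+d+t_k\,e^{2w'}\big).
\]

These are three equations in $t,d$. Their quadratic parts are $\ell_3\ell_{-3}$, $\ell_3\ell_{-1}$ and $\ell_{-3}\ell_1$, where the $\ell_a$ are pairwise independent linear forms. The three products span all quadratic forms, so the quotient ring has dimension at most $3$. The three weights of the one-site cylinder give solutions with $t=t_{k-1},t_k,t_{k+1}$, and these numbers are distinct. Hence these are all the solutions, and they are simple. By induction the limiting system has exactly one solution with $\tilde\tau=\tau_{L-1,k'}$, and it is simple.

As $z_L\to\infty$ the two faces of the last column become mutually inverse braid crossings. So $\epsilon^2D$ tends to the double row on the first $L-1$ sites. For this operator $W_{L,k}$ has a filtration with factors
\begin{equation}\label{branch}
W_{L-1,k},\qquad W_{L-1,k-1},\qquad W_{L-1,k+1},
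\end{equation}
according to whether the last site carries a vacancy, a leg or an arc. By induction, some eigenvalue $\tau$ on $W_{L,k}$ therefore has $\tilde\tau\to\tau_{L-1,k'}$. The same is true of $\tau_{L,k}$, by (\ref{lim}). In both cases $d$ stays bounded, by the first equation (\ref{fus}) with $j=L$. The two solutions thus converge to the same simple solution. They coincide, and are simple, for large $z_L$. Analyticity completes the induction. \done

\section{Identification of the largest eigenvalue}

The spectral radius of a primitive matrix is a simple eigenvalue, the {\it Perron eigenvalue}. It is the only eigenvalue with a non-negative eigenvector, and that eigenvector is positive. Consequently, along a continuous path of primitive matrices, a continuous eigenvalue which is the Perron eigenvalue at one point remains so everywhere. We call this the continuity principle.

Put
\[
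E_y(v)=\log\left|\frac{\sinh(v+i\lambda+iy)}{\sinh(v+i\lambda-iy)}\right|.
\]
On the strip $\alpha(0)=\gamma(0)=0$, so
\begin{equation}\label{r}
\tau_{L,k}(0)=\sin^2(3\lambda)\,r_{L,k}^2,\qquad
r_{L,k}=|\phi(3i\lambda/2)|\,\exp\Big(2\sum_jE_{\lambda/2}(v_j)\Big).
\end{equation}

\head{Proposition 4.} {\it On the strip with all $\zeta_j$ equal to $\zeta\in[0,\lambda/2]$, the number $r_{L,k}$ is the Perron eigenvalue of $S$.}

\head{Proof.} By Proposition 3, $r_{L,k}^2$ is an eigenvalue of $S^2$. By the continuity principle it is enough to treat $\zeta=0$.

We first show that $r_{L,k}$ strictly decreases with $k$. Let $v$ be the solution with $M$ roots, and let $v'$ consist of the first $M$ roots of the solution with $M+1$ roots. Then $F_j(v')\le0$, since the omitted root contributes positively. Suppose that $\max_l(v_l'-v_l)$ is positive and is attained at $j$, and put $\bar v_l=\max(v_l,v'_l)$. For positive arguments $F_j$ decreases in each $v_l$ with $l\ne j$, because $J$ decreases. Also $\bar v_j>v_j$ and $\bar v_j\pm\bar v_l\ge v_j\pm v_l$. Hence
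\[
0\ge F_j(v')\ge F_j(\bar v)>F_j(v)=0,
\]
a contradiction. So $v_l'\le v_l$ for all $l$. The function $E_{\lambda/2}$ is positive and decreasing for $v>0$, and the claim follows from (\ref{r}).

We now use induction on $L$, the case $L=0$ being trivial. Take $z_1=\dots=z_{L-1}=0$ and let $z_L$ run over $[0,\infty)$. The last column then forms a dressed solution of the reflection equation \cite{Skl}, \cite{IO}, that is, a boundary impurity (cf.\ \cite{FZ}). In $S$ this column has a vacant side E, so only $\rho_1,\dots,\rho_4$ occur in it. Its parameter is $3\lambda/2+iz_L$, whence $\rho_1,\rho_2>0$ and $\rho_4=\bar\rho_3\ne0$. The weight $\rho_3$ empties the last site and $\rho_4$ fills it. Multiplying the states whose last site is occupied by a phase replaces both weights by $|\rho_3|$. Thus $S$ is conjugate to a primitive matrix for every real $z_L$.

As $z_L\to\infty$, the matrix $S/\sinh^2z_L$ tends to the row on the first $L-1$ sites. By (\ref{branch}), the induction hypothesis and the monotonicity just proved, the spectral radius of the limit is the simple eigenvalue $r_{L-1,k'}$, and all other eigenvalues have smaller modulus. By (\ref{lim}), $r_{L,k}$ is the Perron eigenvalue for large $z_L$. The continuity principle carries this back to $z_L=0$. \done

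\head{Proposition 5.} {\it On the cylinder let all $\zeta_j$ vanish, and let $\varphi=0$ if $k\ge1$. Then $\tau_{L,k}$ has a positive eigenvector.}

\head{Proof.} By the continuity principle we may take $\varphi=0$. We fix $k$ and use induction on $L$. For $L=\max(k,1)$ the space is one-dimensional. For larger $L$ consider the inhomogeneities
\[
(-\zeta,\zeta,0,\dots,0),\qquad0\le\zeta\le\lambda.
\]
The matrix $\T(0)$ is primitive for $\zeta\le\lambda/2$. By the continuity principle it suffices to find a positive eigenvector at $\zeta=\lambda/2$.

\smallskip\noindent
\underline{Step 1.} For $\lambda/2\le\zeta\le\lambda$ we construct a non-negative matrix $U(\zeta)$ which commutes with $T$.

Consider a cyclic sequence of inhomogeneities $(\zeta,0^a,-\zeta,0^b)$ with $b\ge1$. Split the first zero of the last block into $(\lambda,-\lambda)$ by $Y^*$. Move $\lambda$ to the left past $-\zeta$. Move $-\lambda$ to the right, around the cylinder, past $0^{b-1}$, $\zeta$ and $0^a$. Then merge the adjacent pair $(-\lambda,\lambda)$ by $Y$. The result is $(\zeta,0^{a+1},-\zeta,0^{b-1})$. We call this operator a {\it layer}. Its exchanges are $\check R(\lambda)$ and $\check R(\lambda+\zeta)$, so it is non-negative. By (c) it intertwines the transfer matrices of the two sequences, the two factors $\eta$ cancelling.

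Let $U(\zeta)$ be $\check R(2\zeta)$ on the first two sites, followed by $L-2$ layers and by the rotation which restores the original sequence. It is non-negative because $\lambda\le2\zeta\le2\lambda$, and it commutes with $T$.

For $\zeta<\lambda$ it is primitive. Indeed, entrywise, $\check R(2\zeta)$ dominates a positive multiple of the identity, and $\check R(\lambda+\zeta)$ dominates a positive multiple of $\check R(\lambda)$. A layer whose exchanges are all $\check R(\lambda)$ is a row of $2L$ triangles. So $U(\zeta)$ dominates a positive multiple of $H_L^{L-2}$ times a rotation, and rotations commute with $H_L$. This proves the claim for $L\ge3$. For $L=2$ it is seen directly on the two or three link states.

At $\zeta=\lambda$ we have $U(\lambda)=U'Y$. The operator $YU'$ is a tiling by equilateral triangles of the region between two horizontal circles of length $L-1$. It is therefore a positive multiple of a power of $H_{L-1}$ times a rotation. In particular $U(\lambda)$ has positive spectral radius.

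\smallskip\noindent
\underline{Step 2.} For $\lambda/2\le\zeta<\lambda$ let $\psi_\zeta$ be the normalized positive eigenvector of $U(\zeta)$. It is an eigenvector of $T$, with an eigenvalue $\tau_\zeta$ analytic in $\zeta$. Let $\psi$ be a limit point of $\psi_\zeta$ as $\zeta\to\lambda$. The spectral radius is continuous, so $U(\lambda)\psi\ne0$ and hence $Y\psi\ne0$. By (\ref{tri}), $Y\psi$ is a non-negative eigenvector of the homogeneous chain of length $L-1$. The induction hypothesis gives
\begin{equation}\label{lim2}
\tau_\zeta\longrightarrow\eta\,\tau_{L-1,k}\qquad(\zeta\to\lambda).
\end{equation}

\noindent
\underline{Step 3.} The function $\tau_{L,k}$ has the same limit. As $\zeta\to\lambda$, the contribution of the first two sites to $Z$ tends to $\frac12\,{\rm sgn}\,v+\theta_{2\lambda}(v)$. So $\Phi$ converges locally uniformly to a strictly convex function.

Add a root $0$ to the solution of length $L-1$. Since $\theta_{2\lambda}+\vartheta=\theta_\lambda$, the limiting counting function of this collection is $Z_{L-1}+\frac12\,{\rm sgn}$. It gives the correct value $I_j$ at every non-zero root. By symmetry $Z_{L-1}(0)=0$, and the one or two roots at zero have $|I_j|\le1/2$. Thus zero is a subgradient of the limiting function at this collection, which is therefore its minimizer. The minimizers of $\Phi$ converge to it, so $Q\to Q_{L-1}\sinh w$. Substitution in (\ref{tau}) gives $\tau_{L,k}\to\eta\,\tau_{L-1,k}$.

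\smallskip\noindent
\underline{Step 4.} The limit in (\ref{lim2}) has algebraic multiplicity one. To see this, take $\zeta=u=\lambda$. The first two faces have parameters $2\lambda$ and $0$, so the first two incoming sites enter the same triangle, and $T$ vanishes on $\ker Y$. On the quotient $W_{L-1,k}$ it acts by (\ref{tri}) as a positive multiple of $H_{L-1}$, whose Perron eigenvalue is simple.

By Proposition 3 and Steps 2 and 3, it follows that $\tau_\zeta=\tau_{L,k}$ for $\zeta$ near $\lambda$. By analyticity this holds down to $\zeta=\lambda/2$, where $\psi_\zeta$ is the required eigenvector. \done

We now drop the assumption (\ref{base}). For $\lambda<\pi/6$, which includes the self-avoiding walk, $J$ changes sign and the convexity argument is not available.

\head{Proposition 6.} {\it Under the assumptions of the Theorem there is an ordered solution, for the inhomogeneities of $H_L$, such that
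\begin{equation}\label{Ls}
\log\Lambda_{L,k}=2L\log x+2\sum_jE_{\lambda/2}(v_j)
\end{equation}
on the strip, and
\begin{equation}\label{Lc}
\log\Lambda_{L,k}=2L\log x+\lim_{v_0\to0}\Big(\log|1+{\sf a}(v_0)|+\sum_jE_\lambda(v_j-v_0)\Big)
\end{equation}
on the cylinder.}

\head{Proof.} In the range (\ref{base}) this follows from Propositions 4 and 5, by (\ref{r}) and by (\ref{half}) at $w\to0$. We continue in $\lambda$ with $\varphi$ fixed. For $n>0$ the positive eigenvector of $H_L$ is an eigenvector of $\T$, and its eigenvalue $\tau_\lambda$ is analytic in $\lambda$.

For $\tau=\tau_\lambda$, the equality of the two outer expressions in (\ref{half}) is a linear system for the coefficients of $Q$. Normalize the leading coefficient of $Q$ at $w=+\infty$ to $1$. Suppose that the difference of two solutions behaves like $e^{-mw}Q$, with $m$ a positive integer. Comparing leading terms shows that $y=\Omega_+e^{-2i\lambda m}$ satisfies
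\[
(y-1)(y-\Omega_+)(y-\Omega_+^{-1})=0.
\]
By (\ref{asym}) this happens for only countably many $\lambda$. So the normalized solution is unique for generic $\lambda$. By Cramer's rule its coefficients extend to real meromorphic functions of $\lambda\in(\pi/8,3\pi/8)$.

Take the maximal interval containing (\ref{base}) on which the roots of this $Q$ form an analytic ordered solution. Let $\lambda_*$ be an endpoint at which $c_0>0$. By (\ref{coer}) the roots stay bounded as $\lambda\to\lambda_*$. Any limit is again an ordered solution, because one continuous function $Z$ takes distinct values at the roots, and $Z(0)=0$ on the strip. If $n(\lambda_*)>0$, it follows that $Q$ is regular at $\lambda_*$ and has simple real roots there. The roots and the identities (\ref{BE}) then continue analytically past $\lambda_*$, contradicting maximality.

The solution therefore reaches every required $\lambda$ with $n>0$, and (\ref{tau}), (\ref{Ls}) and (\ref{Lc}) continue with it. For $n=0$ take a limit of ordered solutions and use the continuity of the spectral radius. \done

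\section{Finite-size corrections}

Take the solution of Proposition 6. In this Section constants do not depend on $L$.

Let ${\cal V}$ be the set $\{v_j\}$ on the cylinder and $\{0,\pm v_j\}$ on the strip. Put
\[
N(v)=\tfrac12\sum_{v'\in{\cal V}}{\rm sgn}(v-v'),\qquad\sigma=Z-N.
\]
By (\ref{BE}), $\sigma$ jumps from $1/2$ to $-1/2$ at each point of ${\cal V}$. Its limits $\sigma_\pm=\sigma(\pm\infty)$ are
\begin{equation}\label{sig}
\sigma_\pm=\frac\varphi2\pm\frac{gk}4\quad\mbox{(cylinder)},\qquad
\sigma_\pm=\pm\frac{gk+g-1}2\quad\mbox{(strip)}.
\end{equation}

With $\hat F(p)=\int F(v)e^{ipv}dv$ we have
\[
\widehat{\theta_a'}=\frac{\sinh((\frac\pi2-a)p)}{\sinh\frac{\pi p}2},\qquad
1-\hat J=(2\cosh\lambda p-1)\,\widehat{\theta_\lambda'},\qquad
\hat E_y=2\pi\,\frac{\sinh yp}p\,\widehat{\theta_\lambda'}.
\]
Define $G$ by $1+\hat G=(1-\hat J)^{-1}$. It is even and smooth, all its derivatives decay exponentially, and $1+\int G=2/g$. Put $\mu=\pi/3\lambda$. The function with transform $(2\cosh\lambda p-1)^{-1}$ is
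\[
s_0(v)=\frac1{6\lambda}\left(\frac1{\cosh(\mu v+i\pi/6)}+\frac1{\cosh(\mu v-i\pi/6)}\right).
\]
We treat the two geometries together, using the following notation.
\[
\begin{array}{c|c|c}
&\mbox{cylinder}&\mbox{strip}\\ \hline
s(v)&s_0(v)&2\,{\rm Re}\,s_0(v+i\lambda/2)\\
b(v)&\varphi/2&2\theta_{\lambda/2}(v)-\vartheta(2v)-\vartheta(v)\\
y&\lambda&\lambda/2\\
\kappa&\sqrt3\,\pi&\pi/\sqrt3
\end{array}
\]
In both cases $s$ is positive and comparable to $e^{-\mu|v|}$. With $Z_0=L\int_0^vs$, the definition of $Z$ takes the two equivalent forms
\begin{equation}\label{nlie}
Z-Z_0=b+J*(N-Z_0),\qquad Z=Z_0+b+G*b-G*\sigma.
\end{equation}

\head{Proposition 7.} {\it Let $0<a<2$. If a function $h$ and its first two derivatives are $O(e^{-a\mu|v|})$, then $\int h\,\sigma\,dv=O(L^{-a})$.}

\head{Proof.} First, $\|J\|_1<1$. Indeed, $\int J=2\lambda/\pi$ and $\int\theta'_\lambda=1-2\lambda/\pi$, and (\ref{J}) gives $J\ge-(\sqrt2-1)\theta_\lambda'$, where $2(\sqrt2-1)<1$.

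The function $N-Z_0$ decreases between the points of ${\cal V}$, and its limits at infinity are $O(1)$. Its one-sided values at a point of ${\cal V}$ are $Z-Z_0\pm\frac12$. By (\ref{nlie}),
\[
\|N-Z_0\|_\infty\le O(1)+\|J\|_1\,\|N-Z_0\|_\infty.
\]
So $N-Z_0$ is bounded. Hence so are $\sigma$ and each derivative of $Z-Z_0$.

Let $V=\mu^{-1}\log L-C_1$ with $C_1$ large. For $|v|\le V+1$ the derivative $Z'$ is large and comparable to $Le^{-\mu|v|}$, and the higher derivatives are $O(Z')$. Since $\sigma$ is bounded, every unit interval there meets ${\cal V}$. Thus on $[-V,V]$
\begin{equation}\label{saw}
\sigma=\{Z-I_1\}-\tfrac12,
\end{equation}
where the braces denote the fractional part. Integrate by parts twice on this interval, using periodic primitives of the sawtooth function. The remaining integrand is $O(L^{-2}e^{(2-a)\mu|v|})$. Its integral, the boundary terms and the integral over $|v|>V$ are all $O(L^{-a})$. \done

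Let $\chi$ be a smooth function equal to $0$ for $v\le1$ and to $1$ for $v\ge2$. The next statement is a real-variable form of the integration argument of \cite{KBP}, \cite{DdV}.

\head{Proposition 8.} {\it For some $\delta>0$,}
\[
\pm L\int\chi(\pm v)\,s(v)\,\sigma(v)\,dv=\frac{\sigma_\pm^2}g-\frac1{24}+O(L^{-\delta}).
\]

\head{Proof.} We take the upper sign; the other case is its mirror image. The function $\sigma^2$ is continuous, with derivative $2\sigma Z'$. By (\ref{saw}), $\int\chi'\sigma^2=\frac1{12}+O(L^{-1})$. Hence
\[
\int\chi\,\sigma Z'=\frac{\sigma_+^2}2-\frac1{24}+O(L^{-1}).
\]
By (\ref{nlie}),
\[
Z'=Ls-G'*(\chi\sigma)+\big[(b+G*b)'-G'*((1-\chi)\sigma)\big].
\]
The square bracket multiplied by $\chi$ decays exponentially together with its derivatives, uniformly in $L$. By Proposition 7 it contributes $O(L^{-\delta})$.

Write $\chi\sigma$ as $\sigma_+{\bf 1}_{v>0}$ plus an integrable function. Since $G'$ is odd, all terms containing that function cancel in the following integral, and
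\[
\int(\chi\sigma)\;G'*(\chi\sigma)=\sigma_+^2\int_0^\infty G=\sigma_+^2\Big(\frac1g-\frac12\Big).
\]
Combining the three formulas gives the result. \done

\head{Proof of the Theorem.} Put $\varepsilon=E_y+G*E_y$. The Fourier transforms above give $\varepsilon'(v)=2\pi\,{\rm Im}\,s_0(v+iy)$ for $v\ne0$. Consequently, for $|v|\ge1/2$,
\begin{equation}\label{tail}
\varepsilon'(v)=-\kappa\,s(v)\,\big(\chi(v)-\chi(-v)\big)+O(e^{-3\mu|v|}),
\end{equation}
and this estimate can be differentiated.

\smallskip\noindent
\underline{Strip.} The sum in (\ref{Ls}) equals $\int E_y\,dN-E_y(0)$. By (\ref{nlie}),
\begin{equation}\label{dress}
\int E_y\,dN=L\int E_y\,s\,dv+\int\varepsilon\,db+\int\varepsilon'\sigma\,dv.
\end{equation}
By Parseval's formula, $\int E_ys$ is the integral in (\ref{free}), in both geometries. The terms independent of $L$ add up to
\begin{equation}\label{fs}
f_s=\int\varepsilon\,db-E_{\lambda/2}(0).
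\end{equation}
The function $\varepsilon$ is smooth. So (\ref{tail}), Proposition 7 with $a=3/2$ and Proposition 8 give
\begin{equation}\label{fin}
\int\varepsilon'\sigma\,dv=-\frac\kappa L\left(\frac{\sigma_+^2+\sigma_-^2}g-\frac1{12}\right)+O(L^{-1-\delta})
\end{equation}
for some $\delta>0$. Substituting (\ref{sig}) we obtain (\ref{str}).

\smallskip\noindent
\underline{Cylinder.} Here $db=0$. Take $v_0\notin{\cal V}$ with $|v_0|\le L^{-3}$, and use (\ref{dress}) with $E_y$ and $\varepsilon$ translated by $v_0$. The last integral is now a principal value. The translation changes the first term, and the part of the last term away from the origin, by $O(L^{-2})$.

It remains to treat the pole of $\varepsilon'$. Let $\chi_0$ be a smooth function supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. On $[-1,1]$ the function
\[
\varepsilon'(v-v_0)+\frac{Z'(v)}{Z(v)-Z(v_0)}
\]
is smooth, with derivatives bounded uniformly in $L$. Multiplied by $\chi_0$, it contributes $O(L^{-3/2})$ by Proposition 7. In the remaining term use the variable $t=Z(v)-I_1$ and put $t_0=Z(v_0)-I_1$. In this variable $\chi_0$ varies on the scale $L$, so two integrations by parts remove it with an error $O(L^{-2})$. The Fourier series of the sawtooth function gives
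\[
-\,{\rm p.v.}\int\frac{\{t\}-\frac12}{t-t_0}\,dt=-\log|2\sin\pi t_0|=-\log|1+{\sf a}(v_0)|.
\]
This cancels the first term under the limit in (\ref{Lc}). The part with $1-\chi_0$ equals the right-hand side of (\ref{fin}), as before. Letting $v_0\to0$ and substituting (\ref{sig}) we obtain (\ref{cyl}). \done

\section{Relations to self-avoiding walks}

Let $g=3/2$, so that $n=0$ and $x=(2+\sqrt2)^{-1/2}$. For $k\ge1$ the number $-\log\Lambda_{L,k}$ is the decay rate per row of the critical generating function of $k$ mutually avoiding self-avoiding walks.

\head{Proposition 9.} {\it For every $k\ge1$,}
\[
\lim_{L\to\infty}\big(-L\log\Lambda_{L,k}\big)=
\begin{cases}\displaystyle\sqrt3\,\pi\cdot\frac{9k^2-4}{48}&\mbox{\it on the cylinder},\\[3mm]
\displaystyle\frac{2\pi}{\sqrt3}\cdot\frac{k(3k+2)}8&\mbox{\it on the strip}.\end{cases}
\]

\head{Proof.} By the Theorem it suffices to show that $f=f_s=0$. Consider the strip. For $n=0$, joining the two legs into an arc defines an intertwiner $W_{L,2}\to W_{L,0}$. Its image is spanned by the non-empty states, and $H_L$ acts as $1$ on the quotient. Hence $1\le\Lambda_{L,0}\le\max(1,\Lambda_{L,2})$. By (\ref{str}), $\Lambda_{L,2}<\Lambda_{L,0}$ for large $L$. So $\Lambda_{L,0}=1$ for large $L$, and (\ref{str}) gives $f=f_s=0$. \done

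The first values are $x_1=5/48$, $x_2=2/3$ and $h_1=5/8$. Under the usual scaling relations the first two correspond to Nienhuis's exponents $\eta=5/24$ and $\nu=3/4$.

\head{Remark 1.} Let $0<n<2$, $g>2/3$ and $\tilde n=n$, so that $\varphi=|g-1|$. The mean number per row of non-contractible loops on the infinite cylinder is $\partial\log\Lambda_{L,0}/\partial\log\tilde n$. The function $\log\Lambda_{L,0}$ is convex in $\log\tilde n$, so the limit in (\ref{cyl}) may be differentiated. This number is therefore asymptotic to $\sqrt3\,\varphi\cot(\pi\varphi)/(gL)$. In particular, loops winding around the cylinder occur at a rate of order $1/L$ at the critical point for $0<n<1$ as well.

\head{Remark 2.} The exponents are obtained here as amplitudes on infinitely long cylinders and strips. We do not prove the corresponding power laws in the plane, or conformal invariance. The restrictions for $k=0$ are the condition $c_0>0$ in (\ref{coer}), which keeps the roots finite. For $\tilde n=n$ they exclude only the part $n\le1$ of the dense branch, and no point of the critical line.

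\end{document}
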